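\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\title{The size of reliable sets of witnesses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R(x)$ be the least number of fixed bases with which the Miller--Rabin test recognizes every odd composite number up to $x$. Adleman's argument gives $R(x)\ll\log x$, and in 1994 Alford, Granville and Pomerance obtained a lower bound of the shape $(\log x)^{o(1)}$. We prove that $R(x)\gg\log x/(\log\log x)^7$, so that $R(x)=(\log x)^{1+o(1)}$. We also show that the least witness for $n$ is $\gg\log n/(\log\log n)^6$ infinitely often, and that infinitely many Carmichael numbers $n$ have only $O((\log\log\log n)^5)$ prime factors. All results are unconditional.
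\end{abstract}

\maketitle

\section{The problem and set-up}

The test of Miller \cite{Mi76} and Rabin \cite{Ra80} is the usual way of showing that a number is composite. Let $n>1$ be odd, and write $n-1=2^em$ with $m$ odd. If $n$ is prime and does not divide $b$, then
\begin{equation}\label{strong}
b^m\equiv1\pmod n\qquad\text{or}\qquad b^{2^im}\equiv-1\pmod n\quad\text{for some }0\le i<e.
\end{equation}
A composite $n$ satisfying \eqref{strong} is a \emph{strong pseudoprime} to base $b$. An integer $b$ is a \emph{witness} for $n$ if $n\nmid b$ and \eqref{strong} fails. The test becomes deterministic on a given range once one has a list of bases that is known to work there. For example, the first twelve primes suffice up to $3\cdot10^{23}$ \cite{SW17}.

We call a set of integers \emph{reliable up to $x$} if it contains a witness for every odd composite $n\le x$, and we let $R(x)$ be the least size of such a set. We write $w(n)$ for the least positive witness for $n$, and $\log_k$ for the $k$-fold iterated logarithm.

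The problem is to find how fast $R(x)$ grows. An upper bound follows from Adleman's counting argument \cite{Ad78}; see also \cite{AGP94b}.

\begin{theorem}[Adleman]\label{adleman}
For large $x$ there is a set of at most $3\log x$ integers in $[1,x]$ that is reliable up to $x$.
\end{theorem}

Lower bounds require composite numbers that pass many tests at once. The first was proved in \cite{AGP94b}, by adapting the proof in \cite{AGP94a} that there are infinitely many Carmichael numbers.

\begin{theorem}[Alford--Granville--Pomerance]\label{agp}
For large $x$, no set of at most $(\log x)^{1/(3\log_3x)}$ integers in $[1,x]$ is reliable up to $x$. Moreover, $w(n)>(\log n)^{1/(3\log_3n)}$ for infinitely many $n$.
\end{theorem}

The exponent in Theorem \ref{agp} tends to $0$, while the one in Theorem \ref{adleman} is $1$. We know of no later improvement of Theorem \ref{agp}. Recent work has determined the exponent in the count of Carmichael numbers (see \cite{Gr26}) and has shown that they can have any prescribed large number of prime factors \cite{LW25}. Those constructions multiply together $(\log n)^{1-o(1)}$ primes and do not address the present question. For explicit examples passing many tests, see \cite{GSW26}.

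We show that the correct exponent is $1$.

\begin{theorem}\label{main}
There is a constant $c>0$ such that the following holds for all large $x$. For every set $\cB$ of at most $c\log x/(\log_2x)^7$ integers, there is a Carmichael number $n\le x$ for which no product of elements of $\cB$, with repetitions allowed, is a witness. If $0<|b|\le x$ for all $b\in\cB$, then $n$ can also be taken coprime to all of them. In particular,
\[
\frac{\log x}{(\log_2x)^7}\ll R(x)\ll\log x .
\]
\end{theorem}

The lower bound places no restriction on the size of the bases. It comes from a Ramsey-type statement, in which $\omega(n)$ denotes the number of prime factors of $n$.

\begin{theorem}\label{colour}
There is a constant $C_0\ge1$ such that the following holds for all large $X$. Suppose that the primes in $(\sqrt X,X]$ are coloured with at most $M$ colours, where
\[
1\le M\le\exp\big(10^{-5}\log X/(\log_2X)^2\big).
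\]
Then there is a Carmichael number $n$ whose prime factors lie in $(\sqrt X,X]$, are congruent to $3$ modulo $4$, and all have the same colour, and for which
\[
\omega(n)\le C_0\big(\log_2(M\log X)\big)^5 .
\]
\end{theorem}

We do not determine the exact power of $\log_2x$ in Theorem \ref{main}, and we do not expect $7$ to be optimal.

There are two further consequences. The first concerns the least witness. A heuristic argument in \cite{AGP94b} suggests that its maximal order is $\log n\log_2n$, and the extended Riemann hypothesis gives $w(n)\le2(\log n)^2$ \cite{Ba90}. We come within a power of $\log_2n$ of the predicted size.

\begin{corollary}\label{least}
There are infinitely many Carmichael numbers $n$ with
\[
w(n)\gg\frac{\log n}{(\log_2n)^6}.
\]
For $k\ge2$, the least strong pseudoprime to the first $k$ prime bases is at most $\exp(O(k(\log k)^7))$.
\end{corollary}

\begin{proof}
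Put $y=c\log x/(3(\log_2x)^6)$. For large $x$, Theorem \ref{main} applies to the set of primes up to $y$, and gives a Carmichael number $n\le x$ with $w(n)>y$. Since $n>w(n)$, these numbers tend to infinity with $x$. For the second claim, apply Theorem \ref{main} to the first $k$ primes, taking $\log x$ to be a large constant multiple of $k(\log k)^7$.
\end{proof}

The second concerns Carmichael numbers with few prime factors. It is conjectured that for each $k\ge3$ there are infinitely many with exactly $k$ prime factors \cite{GP02}. This is not known for any $k$, and we do not prove it, but we can make $k$ grow very slowly.

\begin{corollary}\label{few}
There are infinitely many Carmichael numbers $n$ with $\omega(n)\ll(\log_3n)^5$.
\end{corollary}

\begin{proof}
Take $M=1$ in Theorem \ref{colour}, and note that $n>X$.
\end{proof}

The outline of our construction is that of Erd\H{o}s \cite{Er56} and of \cite{AGP94a,AGP94b}. One takes a product $L$ of $s$ primes, finds $t$ such that $dt+1$ is prime for many $d\mid L$, keeps those primes that share the same Legendre symbols, and looks for a subproduct congruent to $1$ modulo $L$. The loss in Theorem \ref{agp} arises at the last step. That step uses the Davenport constant of $(\mathbb Z/L\mathbb Z)^\times$, which is at least $s$ and at least the exponent of the group.

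We replace it by a zero-sum theorem (Theorem \ref{zerosum}) that needs only $O((\log s)^5)$ factors. Its proof uses two freedoms. First, the class of $t$ modulo $L$ may be chosen at random. Second, the congruence is only needed modulo those primes that divide one of the chosen $d$, so a prime that causes trouble can be abandoned. Generic multipliers $t$, and primes $q\mid L$ with $(q-1)/2$ free of small factors, were used for other purposes by Larsen \cite{La25} and by Larsen and Wright \cite{LW25}. Our Lemma \ref{sauer} is a variant for trees of the Sauer--Shelah lemma \cite{Sa72,Sh72}, and the Appendix uses the collision count familiar from universal hashing \cite{CW79}.

\section{Preliminaries on pseudoprimes and primes}

All implied constants are absolute. We first gather what we need about witnesses.

\begin{lemma}\label{basic}
Let $n$ be odd and composite.
\begin{enumerate}[label={\rm(\roman*)},itemsep=0.3em]
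\item The number $n$ is a Carmichael number if and only if it is squarefree and $p-1\mid n-1$ for every prime $p\mid n$.
\item At most $n/3$ residue classes modulo $n$ consist of non-witnesses.
\item Suppose that $n$ is a Carmichael number all of whose prime factors are congruent to $3$ modulo $4$. If the Legendre symbol $(b/p)\in\{0,\pm1\}$ is the same for all $p\mid n$, then $b$ is not a witness for $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Korselt's criterion. By the theorem of Monier \cite{Mo80} and Rabin \cite{Ra80}, at most $(n-1)/4$ classes satisfy \eqref{strong}. Adding the zero class and using $n\ge9$ gives (ii).

For (iii), write $n-1=2^em$ with $m$ odd, and let $\eta$ be the common value of the symbols. For each $p\mid n$, the integer $m$ is an odd multiple of $(p-1)/2$, so $b^m\equiv\eta\pmod p$. Hence $b^m\equiv\eta\pmod n$. If $\eta=0$ then $n\mid b$, and otherwise \eqref{strong} holds.
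\end{proof}

We use two results about primes. The first is the case $B=1/3$ of \cite[(0.3)]{AGP94a}, which is proved in \S2 of that paper.

\begin{lemma}[Alford--Granville--Pomerance]\label{aps}
For each large $X$ there is a set of $O(1)$ exceptional integers, each greater than $\log X$, such that
\[
\pi(y;m,a)\ge\frac{\pi(y)}{2\varphi(m)}
\]
whenever $\gcd(a,m)=1$, $y\le X$, $m\le\min(X^{1/3},\,y/X^{2/3})$, and no exceptional integer divides $m$.
\end{lemma}

The second follows from the linear sieve and the Bombieri--Vinogradov theorem. A stronger form is \cite[Lemma 1]{HB86}.

\begin{lemma}\label{rough}
For large $z$, there are $\gg z/(\log z)^2$ odd primes $q\le z$ such that every prime factor of $(q-1)/2$ exceeds $q^{1/5}$.
\end{lemma}

Finally, we need Kneser's theorem \cite[Th. 5.5]{TV06}.

\begin{lemma}[Kneser]\label{kneser}
Let $V,W$ be nonempty subsets of a finite abelian group, and let $H$ be the stabilizer of the product set $VW$. Then $|VW|\ge|V|+|W|-|H|$.
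\end{lemma}

\section{The upper bound}

We recall the proof of Theorem \ref{adleman}. Let $N=\lfloor x\rfloor$, and let $n\le x$ be odd and composite. By Lemma \ref{basic}(ii), the number of non-witnesses for $n$ in $[1,N]$ is at most
\[
\Big(\frac Nn+1\Big)\frac n3\le\frac{2N}3 .
\]
Choose $k=\lfloor3\log x\rfloor$ integers from $[1,N]$ uniformly and independently. The expected number of odd composite $n\le x$ with no witness among them is at most $x(2/3)^k$, which is less than $1$ for large $x$. Some choice is therefore reliable up to $x$.

\section{The lower bound}

In this section we derive Theorems \ref{colour} and \ref{main} from the following statement, which is proved in \S\ref{seczero}. For the rest of the paper, $s$ is a large integer and
\[
j:=\lceil150\log s\rceil .
\]

\begin{theorem}\label{zerosum}
Let $s$ be large, and let $\cE$ be a set of at most $s$ primes. There are a product $L$ of $s$ distinct primes from $(s^3,s^4]\setminus\cE$ and an integer $t_0$ coprime to $L$ with the following properties. The set
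\[
\cD:=\{d\mid L:\ \gcd(1+t_0d,L)=1\}
\]
has at least $2^{s-1}$ elements. Every $\cA\subseteq\cD$ with $|\cA|\ge2^se^{-s/j}$ has a subset $S$ such that
\begin{equation}\label{target}
2\le|S|\ll(\log s)^5\qquad\text{and}\qquad\prod_{d\in S}(1+t_0d)\equiv1\pmod{\lcm(S)} .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{colour}]
Put $h=\log(4M\log X)$ and $s=\lceil200h\log h\rceil$. Both are large when $X$ is large. We have $j\le200\log h$, and so
\begin{equation}\label{budget}
e^{s/j}\ge e^h=4M\log X .
\end{equation}
The bound on $M$ gives $h\le2\cdot10^{-5}\log X/(\log_2X)^2$, and hence
\[
50s\log s\le2\cdot10^4\,h(\log h)^2\le\log X .
\]

From each exceptional integer in Lemma \ref{aps} that is not a power of $2$, select one odd prime factor. Let $\cE$ be the set of selected primes, and take $L,t_0,\cD$ from Theorem \ref{zerosum}. Then $L\le s^{4s}\le X^{2/25}$, so $4L\le X^{1/12}$. The exceptional integers exceed $4$, so none of them divides $4L^2$.

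Let $Y=X^{3/4}$, and choose $t_1$ with $t_1\equiv t_0\pmod L$ and $t_1\equiv2\pmod4$. For $d\in\cD$, the integer $1+dt_1$ is coprime to $4dL$. Lemma \ref{aps} applies with $y=dY$ and $m=4dL$. It shows that the number of primes $p\le dY$ with $p\equiv1+dt_1\pmod{4dL}$ is at least
\[
\frac{\pi(dY)}{2\varphi(4dL)}\ge\frac{Y}{4L\log X}\ge\frac{X^{2/3}}{\log X}.
\]
Each such prime has the form $dt+1$ with $0<t<Y$ and $t\equiv t_1\pmod{4L}$. After discarding those with $t\le\sqrt X$, at least $Y/(5L\log X)$ remain for each $d$.

There are at most $Y/(3L)$ possible values of $t$, and $|\cD|\ge2^{s-1}$. Hence there is one $t\in(\sqrt X,Y)$ with $t\equiv t_1\pmod{4L}$ such that $dt+1$ is prime for at least $2^s/(4\log X)$ elements $d\in\cD$. These primes lie in $(\sqrt X,X]$ and are congruent to $3$ modulo $4$. By \eqref{budget}, there is a set $\cA\subseteq\cD$ of size at least $2^se^{-s/j}$ for which they all have the same colour.

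Take $S\subseteq\cA$ as in \eqref{target}, and put $n=\prod_{d\in S}(dt+1)$. This number is squarefree and composite. It is congruent to $1$ modulo $t$, and also modulo $\lcm(S)$ because $t\equiv t_0\pmod L$. Since $\gcd(t,L)=1$, we get $dt\mid n-1$ for every $d\in S$. So $n$ is a Carmichael number by Lemma \ref{basic}(i). Finally,
\[
\omega(n)=|S|\ll(\log h)^5\ll\big(\log_2(M\log X)\big)^5 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c=10^{-5}/(3C_0)$, and define $X$ by
\[
\log X=\frac{\log x}{C_0(\log_2x)^5}.
\]
Colour each prime $p\in(\sqrt X,X]$ by the vector $((b/p))_{b\in\cB}$. If $0<|b|\le x$ for all $b\in\cB$, modify the colouring by giving a colour of its own to each prime that divides an element of $\cB$. In either case we use at most $M=3^{|\cB|}+(\log x)^2$ colours. For large $x$,
\[
\log M\le\frac{3c\log x}{(\log_2x)^7}\le\frac{10^{-5}\log X}{(\log_2X)^2}.
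\]

Let $n$ be given by Theorem \ref{colour}. Since $M\log X\le x$, we have $\omega(n)\le C_0(\log_2x)^5$, and so $n\le X^{\omega(n)}\le x$. A prime with a colour of its own cannot divide $n$, which gives the coprimality claim. If $b$ is a product of elements of $\cB$, then $(b/p)$ is the same for all $p\mid n$. By Lemma \ref{basic}(iii), $b$ is not a witness for $n$. The bounds for $R(x)$ follow from this and Theorem \ref{adleman}.
\end{proof}

\section{The zero-sum theorem}\label{seczero}

Throughout this section, $o(\cdot)$ refers to $s\to\infty$ and is uniform in all other data.

Let $\cQ$ be a set of $s$ primes, with product $L$. A partition $\cQ=Q_0\sqcup Q_1\sqcup Q_*$ defines a \emph{box}
\[
\cC=\{d\mid L:\ q\nmid d\text{ for }q\in Q_0,\ \ q\mid d\text{ for }q\in Q_1\}.
\]
There are $3^s$ boxes, and $|\cC|=2^{|Q_*|}$. The primes in $F:=Q_0\cup Q_1$ are the \emph{fixed} primes of the box. We call the box \emph{wide} if $|F|\le9s/10$, and we put
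\[
L_\cC:=\prod_{q\in Q_0\cup Q_*}q .
\]
For an integer $t$, let $N_t(\cC)$ be the number of tuples $(d_1,\dots,d_j,d_1',\dots,d_j')\in\cC^{2j}$ with
\begin{equation}\label{collision}
\prod_{i=1}^j(1+td_i)\equiv\prod_{i=1}^j(1+td_i')\pmod L .
\end{equation}
This congruence holds automatically modulo the primes of $Q_1$. The next result says that, for a suitable choice of $\cQ$ and $t$, it holds modulo $L_\cC$ not much more often than by chance. We prove it in the Appendix.

\begin{theorem}\label{coll}
Let $s$ be large, and let $\cE$ be a set of at most $s$ primes. There are a set $\cQ$ of $s$ primes from $(s^3,s^4]\setminus\cE$, with product $L$, and an integer $t_0$ coprime to $L$, such that:
\begin{enumerate}[label={\rm(\roman*)},itemsep=0.3em]
\item for $q\in\cQ$, every prime factor of $(q-1)/2$ exceeds $\sqrt s$;
\item the set $\cD=\{d\mid L:\gcd(1+t_0d,L)=1\}$ has at least $2^{s-1}$ elements;
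\item every wide box $\cC$ satisfies $N_{t_0}(\cC)\le(e^{43}j)^s\,|\cC|^{2j}/\varphi(L_\cC)$.
\end{enumerate}
\end{theorem}

We fix such $\cQ$ and $t_0$, and set
\[
K:=j^3 .
\]
Let $G_q$ be the group of nonzero squares modulo $q$. We identify $G=\prod_{q\in\cQ}G_q$ with the group of squares in $(\mathbb Z/L\mathbb Z)^\times$, which has index $2^s$. For $S\subseteq\cD$, let $g(S)$ be the class of $\prod_{d\in S}(1+t_0d)$ modulo $L$. For $\cA\subseteq\cD$, define
\[
\Pi(\cA):=G\cap\{g(S):\ S\subseteq\cA,\ 1\le|S|\le2j\}.
\]
We first check that this set is large when $\cA$ is dense in a box.

\begin{lemma}\label{many}
Let $\cC$ be a wide box, and let $\cA\subseteq\cC\cap\cD$ have size $\alpha|\cC|$, where $\alpha^{2j}\ge K^{-s}$. Then
\[
|\Pi(\cA)|\ge\alpha^{2j}(e^{44}j)^{-s}\varphi(L_\cC).
\]
\end{lemma}

\begin{proof}
We have $\alpha\ge2^{-o(s)}$ and $|\cC|\ge2^{s/10}$. So at least half of the tuples in $\cA^j$ have distinct entries. Let $v$ be the number of values of $g(S)$ as $S$ runs over the $j$-element subsets of $\cA$. By the Cauchy--Schwarz inequality and Theorem \ref{coll}(iii),
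\[
v\ge\frac{(|\cA|^j/2)^2}{N_{t_0}(\cC)}\ge\frac14\,\alpha^{2j}(e^{43}j)^{-s}\varphi(L_\cC).
\]
Since $\varphi(L_\cC)\ge s^{3s/10}$ and $K=s^{o(1)}$, this gives in particular $v\ge2^{s+j+1}$.

Choose one set $S$ for each of the $v$ values. At least $v/2^s$ of the chosen sets have $g(S)$ in the same coset of $G$. Let $S_0$ be one of them. Among these sets, at least $v/2^{s+j}$ have the same intersection $I$ with $S_0$. For those $S$, the symmetric differences satisfy
\[
g(S\triangle S_0)=g(S)\,g(S_0)\,g(I)^{-2},
\]
so they give distinct elements of $G$. Each $S\triangle S_0$ has at most $2j$ elements, and at most one is empty. Therefore $|\Pi(\cA)|\ge v/2^{s+j+1}$. The lemma follows because $2^{s+j+3}\le e^s$.
\end{proof}

A large subset of $G$ may still fail to have a short product equal to $1$. The following notion detects the coordinates at which a set is rich enough to be useful.

Let $J\subseteq Q\subseteq\cQ$. A nonempty set $\cT\subseteq\prod_{q\in Q}G_q$ is a \emph{$J$-tree} if, for every $\gamma\in\cT$ and $q\in J$, the elements of $\cT$ that agree with $\gamma$ at all primes of $Q$ below $q$ take at least $|G_q|/K$ different values at $q$. A set \emph{branches on $J$} if it contains a $J$-tree.

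\begin{lemma}\label{sauer}
For $Q\subseteq\cQ$ and $\Pi\subseteq\prod_{q\in Q}G_q$, we have
\[
|\Pi|\le\prod_{q\in Q}|G_q|\cdot\sum_{\substack{J\subseteq Q\\ \Pi\text{ branches on }J}}K^{-|Q\setminus J|}.
\]
\end{lemma}

\begin{proof}
We use induction on $|Q|$. The case $Q=\emptyset$ is clear. Otherwise let $q_1$ be the least prime in $Q$, and put $Q'=Q\setminus\{q_1\}$. For $a\in G_{q_1}$, let $\Pi_a=\{\gamma:(a,\gamma)\in\Pi\}$. For $J'\subseteq Q'$, let $V(J')$ be the set of $a$ for which $\Pi_a$ branches on $J'$. Applying the induction hypothesis to each $\Pi_a$ gives
\[
|\Pi|\le\prod_{q\in Q'}|G_q|\cdot\sum_{J'\subseteq Q'}|V(J')|\,K^{-|Q'\setminus J'|}.
\]
Suppose that $V(J')$ is nonempty. Joining together one $J'$-tree from each $\Pi_a$ with $a\in V(J')$, we obtain a $J'$-tree in $\Pi$. If $|V(J')|\ge|G_{q_1}|/K$, it is also a $(J'\cup\{q_1\})$-tree, and we set $J=J'\cup\{q_1\}$. Otherwise we set $J=J'$. In both cases $\Pi$ branches on $J$, and
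\[
|V(J')|\,K^{-|Q'\setminus J'|}\le|G_{q_1}|\,K^{-|Q\setminus J|}.
\]
Different sets $J'$ give different sets $J$, which completes the induction.
\end{proof}

\begin{lemma}\label{product}
For $1\le i\le m$, let $\cT_i\subseteq G$ be a $J_i$-tree. Suppose that every prime in a set $Q\subseteq\cQ$ belongs to $J_i$ for at least $2K$ indices $i$. Then there are $\gamma_i\in\cT_i$ such that $\gamma_1\cdots\gamma_m\equiv1\pmod q$ for all $q\in Q$.
\end{lemma}

\begin{proof}
We first show that if $V_1,\dots,V_{2K}\subseteq G_q$ each have at least $|G_q|/K$ elements, then $V_1\cdots V_{2K}=G_q$. If not, every partial product is a proper subset of $G_q$, and so has a proper stabilizer. By Theorem \ref{coll}(i), that stabilizer has at most $|G_q|/\sqrt s\le|G_q|/(2K)$ elements. Lemma \ref{kneser} then shows that each new factor adds at least $|G_q|/(2K)$ elements. Thus the full product has at least $|G_q|$ elements, a contradiction.

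Now choose the coordinates of all the $\gamma_i$ one prime at a time, in increasing order of $q\in\cQ$. On reaching $q$, let $V_i$ be the set of values at $q$ taken by those elements of $\cT_i$ that agree with the coordinates of $\gamma_i$ chosen so far. Each $V_i$ is nonempty. If $q\in Q$, then at least $2K$ of these sets have size at least $|G_q|/K$. So $V_1\cdots V_m=G_q$, and we choose values with product $1$. If $q\notin Q$, we choose any values from the sets $V_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zerosum}]
Let $\cA\subseteq\cD$ with $|\cA|\ge2^se^{-s/j}$. We shall find a box in which the trees available from $\cA$ cover every prime that is not fixed.

\medskip

{\bf Step 1.} \emph{Splitting $\cA$.}
To make sure that no divisor is used twice, we take a partition $\cA=\cA_1\sqcup\dots\sqcup\cA_s$ such that
\begin{equation}\label{split}
|\cA_i\cap\cC|\ge\frac{|\cA\cap\cC|}{2s}\qquad\text{for all $i$ and all boxes $\cC$ with }|\cA\cap\cC|\ge2^{s/20}.
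\end{equation}
A uniformly random partition has this property with positive probability. Indeed, by Chernoff's inequality, each of the at most $s3^s$ conditions fails with probability at most $\exp(-2^{s/20}/(8s))$.

For a box $\cC$ and a set $U\subseteq\cQ$, let $r_i(\cC,U)$ be the largest value of $|J\cap U|$ over all $J$ on which $\Pi(\cA_i\cap\cC)\subseteq G$ branches. We take it to be $0$ if $\Pi(\cA_i\cap\cC)$ is empty. Put
\[
r(\cC,U):=\frac1s\sum_{i=1}^sr_i(\cC,U).
\]
Passing to a smaller box can only remove trees. Hence
\begin{equation}\label{mono}
r(\cC',U\cup U')\le r(\cC,U)+r(\cC,U')\qquad\text{whenever }\cC'\subseteq\cC .
\end{equation}

Set $\varepsilon=(\log K)/(4j)$. Then $\varepsilon=o(1)$ and
\begin{equation}\label{eps}
(1\pm\varepsilon)^{2j}=K^{\pm1/2+o(1)}.
\end{equation}
We call a box $\cC$ \emph{admissible} if it is wide and satisfies
\begin{equation}\label{adm}
\frac{|\cA\cap\cC|}{|\cC|}\ge e^{-s/j}(1-\varepsilon)^{|Q_0|}(1+\varepsilon)^{|Q_1|}
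\qquad\text{and}\qquad
r(\cC,F)\le\frac{|F|}{10}.
\end{equation}
The box of all divisors of $L$ is admissible.

\medskip

{\bf Step 2.} \emph{Every admissible box has $|F|\le17s/20$.}
Let $\cC$ be admissible. Choose $i$ with $r_i(\cC,F)\le|F|/10$, and put $\Pi=\Pi(\cA_i\cap\cC)$. We estimate $|\Pi|$ in two ways.

By \eqref{adm} we have $|\cA\cap\cC|\ge2^{s/10-o(s)}$, so \eqref{split} applies. Together with \eqref{eps}, it shows that $\alpha=|\cA_i\cap\cC|/|\cC|$ satisfies
\[
\alpha^{2j}\ge(2s)^{-2j}e^{-2s}(1-\varepsilon)^{2j|Q_0|}(1+\varepsilon)^{2j|Q_1|}=K^{(|Q_1|-|Q_0|)/2+o(s)}.
\]
In particular $\alpha^{2j}\ge K^{-s}$. Since $(e^{44}j)^{-s}=K^{-s/3+o(s)}$, Lemma \ref{many} gives
\begin{equation}\label{lower}
|\Pi|\ge K^{(|Q_1|-|Q_0|)/2-s/3+o(s)}\,\varphi(L_\cC).
\end{equation}

On the other hand, every element of $\Pi$ equals $1$ at the primes of $Q_1$. We may therefore regard $\Pi$ as a subset of $\prod_{q\in Q}G_q$ with $Q=Q_0\cup Q_*$, and a $J$-tree there is also a $J$-tree in $G$. If $\Pi$ branches on $J\subseteq Q$, then
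\[
|Q\setminus J|\ge|Q_0|-|J\cap Q_0|\ge|Q_0|-|F|/10 .
\]
Lemma \ref{sauer} now gives
\begin{equation}\label{upper}
|\Pi|\le2^sK^{-|Q_0|+|F|/10}\,\varphi(L_\cC).
\end{equation}
Comparing \eqref{lower} with \eqref{upper}, and using $2^s=K^{o(s)}$ and $|Q_0|+|Q_1|=|F|$, we find
\[
\frac{|F|}2-\frac{|F|}{10}\le\frac s3+o(s).
\]
Thus $|F|\le(5/6+o(1))s$, which is at most $17s/20$ for large $s$.

\medskip

{\bf Step 3.} \emph{A maximal box.}
From now on, let $\cC$ be an admissible box with $|F|$ as large as possible. We claim that
\begin{equation}\label{rich}
r(\cC,U)>\frac{|U|}{10}\qquad\text{for every nonempty }U\subseteq Q_*\text{ with }|U|\le s/20 .
\end{equation}
Suppose that this fails for some $U$. Divide $\cC$ into $2^{|U|}$ boxes $\cC'$ of equal size, according to which primes of $U$ divide $d$. Each $\cC'$ has $F\cup U$ as its set of fixed primes, so it is wide by Step 2. By \eqref{mono}, each $\cC'$ satisfies the second condition in \eqref{adm}.

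The average of $|\cA\cap\cC'|/|\cC'|$ over these boxes equals $|\cA\cap\cC|/|\cC|$. The average of the right-hand side of the first condition in \eqref{adm} is also unchanged, because $\frac12(1-\varepsilon)+\frac12(1+\varepsilon)=1$. So at least one $\cC'$ satisfies the first condition as well. That box is admissible and has more fixed primes than $\cC$. This contradiction proves \eqref{rich}.

Since $r_i(\cC,U)\le|U|$ for every $i$, it follows from \eqref{rich} that, for each such $U$, at least $s/20$ indices $i$ satisfy $r_i(\cC,U)\ge|U|/20$.

\medskip

{\bf Step 4.} \emph{Covering $Q_*$.}
Let $W\subseteq Q_*$ be nonempty. Choose $U\subseteq W$ with $|U|=\min(|W|,\lfloor s/20\rfloor)$, so that $|U|\ge|W|/21$. By Step 3, there are at least $s/20$ indices $i$ for which $\Pi(\cA_i\cap\cC)$ branches on a set containing at least $|W|/420$ primes of $W$.

Start with $W=Q_*$, remove the primes covered in this way, and repeat. After $O(\log s)$ steps, all of $Q_*$ is covered. Carry out this whole procedure $2K$ times. The total number of steps is $m\ll K\log s$, which is less than $s/20$, so we can use a new index $i$ at every step.

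After relabelling, we have $J_i$-trees $\cT_i\subseteq\Pi(\cA_i\cap\cC)$ for $1\le i\le m$, and each $q\in Q_*$ lies in at least $2K$ of the sets $J_i$. Lemma \ref{product} provides $\gamma_i\in\cT_i$ whose product is $1$ modulo every prime of $Q_*$. Write $\gamma_i=g(S_i)$, where $S_i\subseteq\cA_i\cap\cC$ and $1\le|S_i|\le2j$. The sets $S_i$ are disjoint, and their union $S$ satisfies
\[
2\le m\le|S|\le2jm\ll jK\log s\ll(\log s)^5 .
\]
We have $g(S)\equiv1\pmod q$ for $q\in Q_*$ by construction. The same holds for $q\in Q_1$, since such a prime divides every $d\in S$. No prime of $Q_0$ divides $\lcm(S)$. This proves \eqref{target}.
\end{proof}

\section{Appendix: A bound for collisions}

It remains to prove Theorem \ref{coll}. We first choose $\cQ$ so that a divisor of $L$ is determined by a small number of its nonzero residues. Put
\[
u:=\lceil s/\log s\rceil .
\]

\begin{lemma}\label{sep}
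There is a set $\cQ$ of $s$ primes from $(s^3,s^4]\setminus\cE$ that satisfies Theorem \ref{coll}(i) and has the following property. If $d$ and $d'$ divide $L$, and $d\equiv d'\not\equiv0\pmod q$ for at least $u$ primes $q\in\cQ$, then $d=d'$.
\end{lemma}

\begin{proof}
By Lemma \ref{rough}, at least $s^4/(\log s)^3$ primes in $(s^3,s^4]\setminus\cE$ satisfy the condition in (i). Choose distinct $q_1,\dots,q_s$ among them uniformly at random.

Suppose that the property fails for some $d\ne d'$. Cancelling $\gcd(d,d')$, we obtain pairwise disjoint sets $I,I',T\subseteq\{1,\dots,s\}$, with $I\cup I'\neq\emptyset$ and $|T|=u$, such that $q_i$ divides
\[
\Delta=\prod_{l\in I}q_l-\prod_{l\in I'}q_l
\]
for every $i\in T$.

Fix such a triple of sets, and condition on the primes $q_l$ with $l\in I\cup I'$. Since $0<|\Delta|<s^{4s}$, at most $2s$ primes greater than $s^3$ divide $\Delta$. Revealing the $q_i$ with $i\in T$ one at a time, we see that they all divide $\Delta$ with probability at most
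\[
\left(\frac{2s}{s^4/(\log s)^3-s}\right)^u\le s^{-2u}\le e^{-2s}.
\]
There are at most $4^s$ triples, and $4^se^{-2s}<1$. So some choice has the required property.
\end{proof}

Fix such a set $\cQ$. The next lemma controls the primes modulo which \eqref{collision} holds identically in $t$.

\begin{lemma}\label{degenerate}
Let $\cC$ be a wide box, and choose $d_1,\dots,d_j,d_1',\dots,d_j'\in\cC$ uniformly and independently. Let $Z$ be the set of primes $q\mid L_\cC$ for which
\[
\prod_{i=1}^j(1+d_i\xi)=\prod_{i=1}^j(1+d_i'\xi)\qquad\text{in the polynomial ring }\mathbb F_q[\xi].
\]
Then $\mathbb E\big(s^{4|Z|}\big)\le e^{41s}$.
\end{lemma}

\begin{proof}
Fix $T\subseteq Q_0\cup Q_*$ with $|T|\ge10u$, and condition on $d_1,\dots,d_j$. Call $d\in\cC$ \emph{compatible} if, for every $q\in T$, either $q\mid d$ or $d\equiv d_l\pmod q$ for some $l$. By comparing the roots of the two polynomials, we see that if $Z=T$ then every $d_i'$ is compatible. We count the compatible $d$ in two cases.

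\medskip

{\bf Case 1.} \emph{At least $u$ primes of $T$ do not divide $d$.}
Record $u$ such primes $q$, and for each of them an index $l$ with $d\equiv d_l\pmod q$. By Lemma \ref{sep}, this record determines $d$. The number of such $d$ is therefore at most
\[
\binom su j^u\le(ej\log s)^u=2^{o(s)}.
\]
Since $|\cC|\ge2^{s/10}$, their proportion in $\cC$ is at most $2^{-s/20}\le2^{-|T|/20}$.

\medskip

{\bf Case 2.} \emph{Fewer than $u$ primes of $T$ do not divide $d$.}
If this case occurs, then $|T\cap Q_0|<u$, and so $|T\cap Q_*|\ge9|T|/10$. The number of possibilities for the set $\{q\in T:q\nmid d\}$ is at most
\[
\sum_{i\le|T|/10}\binom{|T|}i\le2^{|T|/2}.
\]
Each possibility accounts for a proportion at most $2^{-|T\cap Q_*|}$ of $\cC$. So the proportion in this case is at most $2^{-2|T|/5}$.

\medskip

Altogether, the proportion of compatible $d$ is at most $2^{-|T|/25}$ for large $s$. The $d_i'$ are independent, $j\ge150\log s$, and $6\log2>4$. Hence
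\[
\Pr(Z=T)\le2^{-j|T|/25}\le s^{-4|T|}.
\]
Summing over these sets $T$, and bounding the contribution of $|Z|<10u$ trivially, we get
\[
\mathbb E\big(s^{4|Z|}\big)\le2^s+s^{40u}\le2^s+s^{40}e^{40s}\le e^{41s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{coll}]
Take $\cQ$ from Lemma \ref{sep}, so that (i) holds. Choose $t$ uniformly from $(\mathbb Z/L\mathbb Z)^\times$. Its residues modulo the primes of $\cQ$ are independent.

Fix a wide box $\cC$ and a tuple in $\cC^{2j}$, and define $Z$ as in Lemma \ref{degenerate}. If $q\mid L_\cC$ and $q\notin Z$, then \eqref{collision} holds modulo $q$ for at most $j$ of the $q-1$ values of $t$, since a nonzero polynomial of degree at most $j$ has at most $j$ roots. If $q\in Z$, it holds with probability $1\le s^4/(q-1)$. So \eqref{collision} has probability at most $j^ss^{4|Z|}/\varphi(L_\cC)$. Summing over all tuples and using Lemma \ref{degenerate}, we obtain
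\[
\mathbb E\,N_t(\cC)\le(e^{41}j)^s\,\frac{|\cC|^{2j}}{\varphi(L_\cC)}.
\]
By Markov's inequality, the bound in (iii) fails for $\cC$ with probability at most $e^{-2s}$. It therefore fails for some wide box with probability at most $3^se^{-2s}=o(1)$.

Finally, for each $d\mid L$, the probability that $\gcd(1+td,L)>1$ is at most $\sum_{q\in\cQ}1/(q-1)\le s^{-2}$. By Markov's inequality again, (ii) fails with probability at most $2s^{-2}$. Hence some $t=t_0$ satisfies both (ii) and (iii).
\end{proof}

\end{document}
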